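\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Incidences and algebraic dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an inverse theorem for the Szemer\'edi--Trotter bound. Suppose that $n$ points and $m$ lines in the real plane, with $Cn^{1/2}\le m\le n^{2-\eps}$, have $\Omega((mn)^{2/3})$ incidences and that the lines split into $O(m^{2/3}n^{-1/3})$ pencils, as they do in the standard extremal examples. We show that a positive proportion of the incidences then lie in a projective image of a grid over the ring of integers of a number field, where the field comes from a finite list. Conversely, every such grid is extremal. As an application, we describe the sets $A\subset\RR$ for which $A+\lambda\cdot A$ is small for as many $\lambda$ as possible. The proof combines Conlon and Lim's version of Freiman's theorem for sums of dilates, the Guth--Katz incidence theorem and an induction on scales.
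\end{abstract}

\section{Introduction}

For a set $P$ of $n$ points and a set $L$ of $m$ lines in the real plane, let $I(P,L)$ be the number of pairs $(p,\ell)\in P\times L$ with $p\in\ell$. The Szemer\'edi--Trotter theorem~\cite{ST83} says that
\begin{equation}\label{eqn:ST}
I(P,L)=O\big((mn)^{2/3}+m+n\big).
\end{equation}
This paper is about the inverse problem of describing the configurations for which $I(P,L)$ has order $(mn)^{2/3}$.

This problem contains a basic question about the sums of dilates $A+\lambda\cdot A=\{a+\lambda a':a,a'\in A\}$. Applied to $P=A\times A$, the bound (\ref{eqn:ST}) shows that, for $1\le H\le c|A|$, at most $O(H^2)$ real numbers $\lambda$ satisfy $|A+\lambda\cdot A|\le H|A|$. Which sets $A$ have this many? For a fixed collection of dilates, the picture is well understood. Konyagin and \L aba~\cite{KL06} showed that $|A+\lambda\cdot A|/|A|$ tends to infinity with $|A|$ when $\lambda$ is transcendental. For algebraic $\lambda_1,\dots,\lambda_k$, Conlon and Lim~\cite{CL25}, following Bukh~\cite{B08} and Krachun and Petrov~\cite{KP24}, found the asymptotic minimum of $|A+\lambda_1\cdot A+\dots+\lambda_k\cdot A|/|A|$. They also showed that this ratio is bounded only for dense subsets of progressions over the ring of integers of $\QQ(\lambda_1,\dots,\lambda_k)$. In the incidence problem, however, no field is given and the number of dilates may be a power of $|A|$.

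The classical extremal examples for (\ref{eqn:ST}), due to Erd\H{o}s and Elekes (see~\cite{E02}), are integer grids, as are the intermediate examples of Sheffer and Silier~\cite{SS24}. Guth and Silier~\cite{GS21} found examples over quadratic fields and Currier~\cite{C23} over arbitrary real number fields. Less is known in the inverse direction. Chang and Solymosi~\cite{CS07} proved that if four large pencils have quadratically many common points, then their centres are collinear and have algebraic cross-ratio. Sheffer and Silier~\cite{SS24} found large parallel or concurrent families of lines in extremal Cartesian products. Katz and Silier~\cite{KS23} studied the cell decompositions of extremal examples, and Currier, Solymosi and Yu~\cite{CSY24} proved a rigidity theorem for them. To our knowledge, no earlier result recovers a grid over a number field.

To state our theorem, define $r$ and $N$ by
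\[n=rN^2,\qquad m=r^2N,\]
so that $(mn)^{2/3}=r^2N^2$. In an extremal configuration, the average point lies on about $r$ lines and the average line contains about $N$ points. A \emph{pencil} is a set of lines through a common point of the projective plane, its \emph{centre}. Any other point lies on at most one line of the pencil, so $L$ cannot be split into fewer than about $r$ pencils. In all of the examples above, $O(r)$ pencils suffice. It is the extremal configurations with this property that we classify.

For a number field $K\subset\RR$ of degree $d$ with ring of integers $\cO_K$ and for $X\ge1$, let
\[\cO_K(X):=\{\alpha\in\cO_K: |\sigma(\alpha)|\le X^{1/d}\text{ for all embeddings }\sigma:K\to\CC\}.\]
This set has $\Theta_K(X)$ elements. For $K=\QQ$, it consists of the integers in $[-X,X]$.

\begin{defn}
For $X,Y,N\ge1$, the \emph{standard configuration} $\cG_K(X,Y,N)$ has point set $\cO_K(XN)\times\cO_K(YN)$. Its lines are those which meet this set and are parallel to a non-zero vector in $\cO_K(X)\times\cO_K(Y)$.
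\end{defn}

Every standard configuration is extremal and has $O(r)$ pencils, with $r$ of order $XY$ (see Proposition~\ref{prop:construction}). Our main result is the converse.

\begin{thm}\label{thm:main}
For all $\delta,\eps>0$, there are a constant $C$ and a finite set $\cK$ of real number fields such that the following holds. Let $P$ be a set of $n=rN^2$ points and $L$ a set of $m=r^2N$ lines in the real projective plane, where $Cn^{1/2}\le m\le n^{2-\eps}$. Suppose that
\[I(P,L)\ge\delta(mn)^{2/3}\]
and that $L$ is a union of at most $r/\delta$ pencils. Then there are $K\in\cK$, numbers $X,Y\ge1$ with $XY\le Cr$ and a projective image $(P_0,L_0)$ of $\cG_K(X,Y,N)$ such that
\[I(P\cap P_0,L\cap L_0)\ge (mn)^{2/3}/C.\]
\end{thm}

We assume no product structure on $P$ and nothing about the position of the centres. The range includes the balanced case $m=n$. Since $\cK$ is finite, both the degree and the discriminant of $K$ are bounded. By duality, the theorem also describes the extremal configurations with $Cm^{1/2}\le n\le m^{2-\eps}$ whose points lie on $O(N)$ lines. It does not settle the inverse problem with no hypothesis on pencils, which we discuss in Section~\ref{sec:conc}.

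For sums of dilates, we obtain the following answer to the question above.

\begin{cor}\label{cor:dilates}
For all $\delta,\eps>0$, there are a constant $C$ and a finite set $\cK$ of real number fields such that the following holds. Suppose that $A\subset\RR$ is finite, that $C\le H\le|A|^{1-\eps}$ and that $|A+\lambda\cdot A|\le H|A|$ for at least $\delta H^2$ real numbers $\lambda$. Then there are $K\in\cK$ and $a,\theta\in\RR$ such that $a+\theta\cdot\cO_K(C|A|)$ contains at least $|A|/C$ elements of $A$.
\end{cor}

\subsection{A sketch of the proof}

The main case is where the lines have only $r$ directions. The usual tools of additive combinatorics cannot be applied to $P$ directly, since they would lose powers of $r$. Instead, for each scale $M\le r$, we group the directions into windows of $M$ consecutive slopes. For each window, we cut $P$ into tubes of $MN^2$ points which lines in those directions tend not to leave. There are then three steps.
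\begin{enumerate}
\item Finding a grid in many tubes when $M$ is a large constant.
\item Merging these grids as $M$ increases to $r$.
\item Showing that, in general, many of the centres are collinear.
\end{enumerate}

In Step 1, we obtain a set with a small sum of dilates. The dilates are forced to lie in a finite set of algebraic numbers, and the theorem of Conlon and Lim places the set in a progression over $\cO_K$. If this progression had two long sides, the configuration would lift to a truly three-dimensional one with more incidences than the Guth--Katz theorem allows.

Step 2 is the main part of the argument. A grid is cut out of a lattice by one convex condition for each embedding of $K$. A counting argument shows that typical grids from $t$ nearby windows overlap in at least a $1/t$ fraction of their points, up to a constant. But the windows are disjoint intervals, so the condition coming from the given real embedding already costs a factor of $t$. Nothing more can be lost, so the lattices and all the other convex conditions agree up to constants. The grids therefore merge with a loss that is independent of $t$. As $t$ may be a small power of $N$, boundedly many merges suffice.

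Step 3 is a second induction on scales. It rests on a sum--product estimate, which shows that grids with different lines at infinity are almost disjoint.

\subsection{Notation}

\begin{itemize}
\item We write $f\ll g$ or $g\gg f$ for $f=O(g)$, and $f\asymp g$ if $f\ll g\ll f$. Implied constants in a conclusion may depend on those in the hypotheses and on the field. In the end, they depend only on $\delta$ and $\eps$. We always take $r$ and $N$ to be large in terms of them.
\item $K\subset\RR$ is a number field of degree $d$. We give $K_\RR:=K\otimes_\QQ\RR$ the norm $\|\alpha\|:=\max_\sigma|\sigma(\alpha)|$.
\item A \emph{grid} with \emph{sides} $X,Y\ge1$ is a set $z+\cO_K(X)u+\cO_K(Y)v$, where $z\in\RR^2$ and $u,v$ is a basis of $\RR^2$.
\item For $a\in\RR$, we set $\pi_a(x,y):=y+ax$. We call $a$ the \emph{slope} of the level sets of $\pi_a$.
\end{itemize}

\subsection{Organisation of the paper}

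Section~\ref{sec:prelim} collects the additive and algebraic tools and checks that standard configurations are extremal. Section~\ref{sec:boxes} proves the overlap estimate behind Step 2, and Section~\ref{sec:tubes} introduces tubes. The three steps are carried out in Sections~\ref{sec:local}, \ref{sec:global} and~\ref{sec:pencils}. Section~\ref{sec:conc} lists some open problems.

\section{Algebraic preliminaries}\label{sec:prelim}

\subsection{Progressions over rings of integers}

We use the standard fact (see~\cite[Chapter 3]{TV06}) that if $\Gamma\subset\RR^k$ is a lattice and $\cB$ is a symmetric convex body such that $\Gamma\cap\cB$ spans $\RR^k$, then
\begin{equation}\label{eqn:count}
|\Gamma\cap\cB|\asymp_k\Vol(\cB)/\det\Gamma.
\end{equation}
Call a convex body in a $K_\RR$-module \emph{balanced} if it is mapped into itself by every $\alpha\in K_\RR$ with $\|\alpha\|\le1$. We need the following versions of John's theorem and Freiman's theorem, both due to Conlon and Lim. They are stated in~\cite{CL25} for an equivalent norm on $K_\RR$.

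\begin{lem}[{\cite[Lemma 4.10]{CL25}}]\label{lem:john}
Let $\Gamma$ be an $\cO_K$-lattice in a $k$-dimensional $K$-vector space $V$. Let $\cB\subset V\otimes_\QQ\RR$ be a balanced convex body such that $\Gamma\cap\cB$ spans $V$ over $K$. Then there are a basis $v_1,\dots,v_k$ of $V$ and $X_1,\dots,X_k\ge1$ with
\[\Gamma\cap\cB\subseteq\sum_j\cO_K(X_j)v_j\qquad\text{and}\qquad X_1\cdots X_k\ll_k|\Gamma\cap\cB|.\]
\end{lem}

\begin{thm}[{\cite[Theorem 1.9]{CL25}}]\label{thm:freiman}
Let $\mu_1,\dots,\mu_k$ span $K$ over $\QQ$. For all $H,p\ge1$, there is $C$ such that the following holds. If $A\subset K$ is finite and $|A+\mu_1\cdot A+\dots+\mu_k\cdot A|\le H|A|$, then
\[A\subseteq v_0+\cO_K(X_1)v_1+\dots+\cO_K(X_h)v_h\]
for some $h\le C$, $v_j\in K$ and $X_j\ge1$ with $X_1\cdots X_h\le C|A|$. Moreover, there is no non-trivial relation $\sum_{j\ge1}\alpha_jv_j=0$ with $\alpha_j\in\cO_K(pX_j)$.
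\end{thm}

\subsection{A finiteness lemma for dilates}

Call finite sets $X,Y$ in an abelian group \emph{commensurable}, written $X\sim Y$, if $|X+Y|\ll\min(|X|,|Y|)$. The Pl\"unnecke--Ruzsa inequalities, including
\begin{equation}\label{eqn:ruzsa}
|X+Y||W|\le|X+W||W+Y|,
\end{equation}
give the following rules (see~\cite[Chapters 2 and 6]{TV06}), which may be used boundedly many times. The relation $\sim$ is transitive. If $X\sim Y$, then $X$ is commensurable with $X$, $-Y$, $X+Y$, $X\cup Y$ and any subset of $Y$ of size $\gg|Y|$. If $X\sim X$, $Y\sim Y$ and $X$ meets a translate of $Y$ in $\gg|X|+|Y|$ elements, then $X\sim Y$.

Our dilates will depend on the set, so we need a uniform version of the Konyagin--\L aba theorem. The use of iterated sums in its proof follows Sanders~\cite{S08}.

\begin{lem}\label{lem:finite}
For every $H$, there is a finite set $\Lambda$ of algebraic numbers such that if $A\subset\RR$ is sufficiently large in terms of $H$ and $|A+\lambda\cdot A|\le H|A|$, then $\lambda\in\Lambda$.
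\end{lem}

\begin{proof}
Assume that $\lambda\ne0$ and let $X=A+A-A-A$. Then $|X|\ll|A|$ and $|X+X+\lambda\cdot X|\le H_1|X|$ for an integer $H_1$ depending only on $H$. By induction, using (\ref{eqn:ruzsa}) with $W=\lambda^{k-1}\cdot X$,
\[|X+\lambda\cdot X+\dots+\lambda^k\cdot X|\le H_1^k|X|\]
for all $k$. By a theorem of Ruzsa~\cite{R94}, $X$ contains a generalised arithmetic progression of bounded dimension and size $\gg|A|$. It therefore contains an arithmetic progression of length $l\ge|A|^c$, where $c=c(H)>0$.

If $b<l$ and $(b+1)^{k+1}>H_1^k|X|$, then two of the sums $\sum_{j=0}^kb_j\lambda^j$ with $b_j\in\{0,\dots,b\}$ coincide. So $\lambda$ is a root of a non-zero integer polynomial of degree at most $k$ with coefficients in $[-b,b]$. Taking $b=l-1$ and $k=\lceil1/c\rceil$ bounds the degree of $\lambda$. Taking $b=H_1$ and $k$ large shows that the primitive minimal polynomial of $\lambda$ has leading coefficient at most $H_1$ and roots of modulus at most $H_1+1$. This leaves finitely many possibilities.
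\end{proof}

\subsection{Lower bound construction}

For completeness, we check that standard configurations are extremal. Similar computations appear in~\cite{C23,GS21,SS24}.

\begin{prop}\label{prop:construction}
Let $r=XY$. Then $\cG_K(X,Y,N)$ has $\asymp rN^2$ points, $O(r^2N)$ lines, $\asymp r$ directions and $\asymp r^2N^2$ incidences.
\end{prop}

\begin{proof}
There are clearly $O(r)$ directions. If $X,Y\ge2^d$, they include all directions determined by the non-collinear set $\cO_K(2^{-d}X)\times\cO_K(2^{-d}Y)$, of which there are $\gg r$ by Ungar's theorem~\cite{U82}. If, say, $X<2^d$, the vectors $(1,\beta)$ give $\gg r$ directions. Each point lies on one line in each direction, which gives the number of incidences. Let $P_0$ be the point set, fix a direction vector $w$ and pick one $z\in P_0$ on each line parallel to $w$. The sets $z+\cO_K(N)w$ are disjoint subsets of $P_0+P_0$, so there are $O(rN)$ such lines.
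\end{proof}

\section{Boxes}\label{sec:boxes}

\subsection{Parallelograms}

For a closed interval $J\subset\RR$ of length $|J|>0$ and for $s>0$, let
\[E(J,s):=\{z\in\RR^2:|\pi_a(z)|\le s|J|^{1/2}\text{ for all }a\in J\}.\]
This is a parallelogram of area $4s^2$. We measure the separation of two disjoint intervals by
\[D(J,J'):=\frac{|\operatorname{conv}(J\cup J')|}{(|J||J'|)^{1/2}}.\]
Given slopes $b_1<b_2<b_3$, we will also use the coordinates
\begin{equation}\label{eqn:coords}
\xi:=(b_3-b_2)\pi_{b_1},\qquad\zeta:=(b_2-b_1)\pi_{b_3},\qquad\text{for which}\quad\xi+\zeta=(b_3-b_1)\pi_{b_2}.
\end{equation}

\begin{lem}\label{lem:real}
Let $J,J'$ be disjoint intervals and $D=D(J,J')$.
\begin{enumerate}
\item The area of $E(J,s)\cap E(J',s')$ is at most $4ss'/D$.
\item If $|J|\le|J'|$, $1\le\tau\le D$ and $J^*\supseteq J$ is an interval of length $\tau|J|$, then $E(J^*,6sD\tau^{-1/2})$ contains both $E(J,s)$ and $E(J',s)$.
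\item Among any $t$ disjoint intervals, at most $8\tau t$ unordered pairs have separation at most $\tau$.
\item Let $J_0$ be the shorter of $[b_1,b_2]$ and $[b_2,b_3]$. Then each parallelogram $\{|\xi|,|\zeta|\le\rho\}$ lies in some $E(J_0,s)$ of at most $8$ times its area.
\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}
\item Keep only the conditions at the two endpoints of $\operatorname{conv}(J\cup J')$.
\item If $z=(x,y)\in E(J,s)$, then $|x|\le2s|J|^{-1/2}$. Hence $|\pi_b(z)|\le3sl|J|^{-1/2}$ whenever $b$ and $J$ lie in an interval of length $l$, and likewise for $J'$. For $b\in J^*$, we may take $l=\tau|J|$ for $J$ and $l=2D(|J||J'|)^{1/2}$ for $J'$. In both cases, $|\pi_b(z)|\le6sD|J|^{1/2}=6sD\tau^{-1/2}|J^*|^{1/2}$.
\item Fix one interval, of length $w$, and an integer $k\ge0$. Its partners with length in $[4^kw,4^{k+1}w)$ lie in an interval of length $2^{k+2}\tau w$, so there are at most $2^{2-k}\tau$ of them. Now sum over $k$.
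\item Let $w\le w'$ be the two lengths. The parallelogram has area $4\rho^2/(ww'(w+w'))\ge2\rho^2/(ww'^2)$. On it, $|\pi_a|\le2\rho/w'$ for all $a\in J_0$, and these conditions define a region of area $16\rho^2/(ww'^2)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Overlapping boxes}

A \emph{$K$-plane} is a set $V=Ku+Kv$, where $u,v$ is a basis of $\RR^2$. The inclusion $K\subset\RR$ splits off a factor $\RR$ from the algebra $K_\RR$. Correspondingly,
\[V\otimes_\QQ\RR=\RR^2\times V',\]
where $V'$ has dimension $2d-2$ and the first component of any $z\in V$ is $z$ itself. This splitting depends only on $V$. We fix a Lebesgue measure on $V'$, giving it measure $1$ if $d=1$.

\begin{defn}
Let $\Gamma$ be a full $\cO_K$-lattice in a $K$-plane $V$ and $\Omega\subseteq V'$ a balanced convex body. The set
\[B=\Gamma\cap(E(J,s)\times\Omega)\subset\RR^2\]
is a \emph{box} if it contains $\cO_K(N)u+\cO_K(N)v$ for some basis $u,v$ of $V$. We regard $V,\Gamma,\Omega,J,s$ as part of the box and call $J$ its \emph{interval}.
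\end{defn}

As $N$ is large, a box spans $V$ over $\QQ$. Thus, by (\ref{eqn:count}),
\begin{equation}\label{eqn:boxsize}
|B+B|\asymp|B|\asymp s^2\Vol(\Omega)/\det\Gamma.
\end{equation}
The next lemma says that if two boxes overlap as much as their intervals allow, then they differ only in their intervals.

\begin{lem}\label{lem:overlap}
Let $B_0,B_1$ be boxes of size $\asymp\nu$ with disjoint intervals, and let $D=D(J_0,J_1)$. If $|B_0\cap B_1|\ge\nu N^{-2/(3d)}$, then $V_0=V_1$ and $|B_0\cap B_1|\ll\nu/D$. If also $|B_0\cap B_1|\gg\nu/D$, then there is a positive integer $q=O(1)$ with
\[\Gamma_1\subseteq q^{-1}\Gamma_0,\qquad\Omega_1\subseteq q\Omega_0,\qquad s_1\le qs_0.\]
\end{lem}

\begin{proof}
Let $W$ be the $\QQ$-span of $B_0\cap B_1$ and suppose that $W\ne V_0$. Take $u,v$ as in the definition of $B_0$. Then some $e\in\{\omega u,\omega v\}$, with $\omega$ in a fixed integral basis of $\cO_K$, lies outside $W$. There are $\gg N^{1/d}$ integer multiples of $e$ in $B_0$. The corresponding translates of $B_0\cap B_1$ are disjoint subsets of $B_0+B_0$. Hence $|B_0\cap B_1|\ll\nu N^{-1/d}$, a contradiction. So $W=V_0$ and, similarly, $W=V_1$.

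We may therefore apply (\ref{eqn:count}) to $B_0\cap B_1$, with lattice $\Gamma=\Gamma_0\cap\Gamma_1$. By Lemma~\ref{lem:real}(1) and (\ref{eqn:boxsize}),
\[|B_0\cap B_1|\ll\frac{s_0s_1\Vol(\Omega_0\cap\Omega_1)}{D\det\Gamma}\ll\frac{\nu}{D}\prod_{i=0}^1\left(\frac{\Vol(\Omega_0\cap\Omega_1)}{\Vol(\Omega_i)}\cdot\frac1{[\Gamma_i:\Gamma]}\right)^{1/2}.\]
Each of the four ratios in the product is at most $1$, which gives the upper bound. If $|B_0\cap B_1|\gg\nu/D$, then each is $\gg1$. Thus, both indices are bounded and $\Vol(\Omega_0)\asymp\Vol(\Omega_0\cap\Omega_1)\asymp\Vol(\Omega_1)$, so that $s_0\asymp s_1$ by (\ref{eqn:boxsize}). Finally, a symmetric convex subset of $\Omega_1$ with volume $\gg\Vol(\Omega_1)$ contains $c\Omega_1$ for some $c\gg1$. Indeed, otherwise it would lie in a slab containing only an $O(c)$ fraction of $\Omega_1$.
\end{proof}

\section{Tubes}\label{sec:tubes}

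This section and the next two prove the following result, which is the parallel case of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:parallel}
For all $\delta,\eps>0$, there are $C$ and a finite set $\cK$ of real number fields such that the following holds whenever $C\le r\le N^{1/\eps}$. Let $P\subset\RR^2$ have at most $rN^2$ points, let $L$ consist of at most $r^2N$ lines in at most $r$ directions and suppose that $I(P,L)\ge\delta r^2N^2$. Then there is a grid over some $K\in\cK$, with sides at least $N$ and size at most $CrN^2$, which contains at least $rN^2/C$ points of $P$ that each lie on at least $\delta r/2$ lines of $L$.
\end{thm}

We first delete the points on fewer than $\delta r/2$ lines. At least half of the incidences remain, and we may now ignore the last condition. Adjusting $\delta$ and $\eps$, we round $r$ up to a power of two and $N$ up to an integer. After a rotation, and adding unused slopes if necessary, the slopes are $a_1<\dots<a_r$.

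For each $i$, order $P$ by the value of $\pi_a$, where $a$ is very slightly larger than $a_i$. Let $\rho_i(p)$ be the \emph{rank} of $p$ in this order. The points on a line of slope $a_i$ have consecutive ranks. Since $\pi_a(p)-\pi_a(p')$ is an affine function of $a$, any two points change order at most once. Therefore,
\begin{equation}\label{eqn:motion}
\sum_{p\in P}\sum_{i<r}|\rho_{i+1}(p)-\rho_i(p)|\le|P|^2\le r^2N^4.
\end{equation}

A \emph{scale} is a power of two $M\le r$. Split the slopes into $r/M$ \emph{windows}, each consisting of $M$ consecutive slopes. For each window, split $P$ into $r/M$ \emph{tubes} by cutting the ranks at the first slope of the window into consecutive blocks of length $MN^2$. Each tube is considered together with its window, so there are $(r/M)^2$ tubes of scale $M$. Each has at most $MN^2$ points.

Given $Q\ge1$, call a point \emph{fast} in a window if its rank at some slope of the window differs from its rank at the first slope by more than $QMN^2$. Otherwise, call it \emph{slow}. By (\ref{eqn:motion}),
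\begin{equation}\label{eqn:fast}
\#\{(p,\text{window of scale }M):p\text{ is fast in the window}\}\le r^2N^2/(QM).
\end{equation}
This bound lets us pass between scales.

\begin{lem}\label{lem:merge}
Suppose that $\gg(r/M)^2$ tubes of scale $M$ each contain a chosen set, called a piece, of size $\gg MN^2$. Let $t\le r/M$ be a power of two. Then $\gg(r/tM)^2$ tubes $T$ of scale $tM$ contain a family $\cS$ of $\asymp t^2$ sets, each of size $\asymp MN^2$, which lie in distinct pieces whose windows are contained in that of $T$. The implied constants do not depend on $t$.
\end{lem}

\begin{proof}
By (\ref{eqn:fast}) at scale $tM$, there are at most $r^2N^2/(QM)$ pairs consisting of a piece and one of its points that is fast in the surrounding window of scale $tM$. If $Q$ is a large constant, then, for at least half of the pieces, at least half of the points are slow. The slow points of a piece meet $O(Q)$ tubes of the larger window, so one such tube contains $\gg MN^2$ of them. Assign this subset to that tube. Subsets with the same window are disjoint, so each tube receives $O(t^2)$ subsets. As there are $\gg t^2(r/tM)^2$ subsets in all, the lemma follows.
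\end{proof}

Each member of $\cS$ inherits a window from its piece. Members that intersect have different windows, so each point lies in at most $t$ members.

\section{The local structure}\label{sec:local}

We start by finding sets of small doubling in the tubes of some bounded scale.

\begin{lem}\label{lem:bsg}
There is a scale $M_0=O(1)$ such that $\gg r^2$ tubes of scale $M_0$ contain a set $S$ with $|S|\gg N^2$, $|S+S|\ll N^2$ and $|\pi_a(S)|\ll N$ for some slope $a$ in the window.
\end{lem}

\begin{proof}
Fix a scale $M$ and let $Q=2/\delta$. By (\ref{eqn:fast}), in at least $\delta r^2N^2/2$ incidences the point is slow in the window of the line. If a line contains $k$ points of $P$, its slow points meet at most $k/(MN^2)+2Q+2$ tubes of that window. Since $I(P,L)\le r^2N^2$, these numbers sum over $L$ to at most $(2Q+3)r^2N$.

Call an incidence $(p,\ell)$ \emph{good} if $\ell$ contains at least $\delta N/(8Q+12)$ points of the tube which contains $p$ and belongs to the window of $\ell$. We have shown that there are at least $\delta r^2N^2/4$ good incidences. Each tube accounts for at most $M^2N^2$ of them, so at least a $\delta/8$ fraction of the tubes account for at least $\delta M^2N^2/8$.

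Let $M=M_0$ be the first scale with $M\ge32/\delta$. In any such tube, at least $2N^2$ points have three or more good incidences. Hence, there are slopes $b_1<b_2<b_3$ and a set $U$ of $\gg N^2$ points having good incidences with all three slopes. Then $|\pi_{b_i}(U)|\ll N$ for each $i$. In the coordinates (\ref{eqn:coords}), this says that $\xi$, $\zeta$ and $\xi+\zeta$ each take $O(N)$ values on $U$. The Balog--Szemer\'edi--Gowers theorem, in Bourgain's form~\cite[Lemma 2.1]{B99}, gives $X\subseteq\xi(U)$ and $Y\subseteq\zeta(U)$ such that $|X-Y|\ll N$ and $S=U\cap(X\times Y)$ has size $\gg N^2$. Then $X\sim Y$, so $|S+S|\le|X+X||Y+Y|\ll N^2$.
\end{proof}

We next turn these sets into boxes. We use the Guth--Katz theorem~\cite{GK15} in the following form (see~\cite{ShS15}). If no plane contains more than $b$ of a set of $l$ lines in $\RR^3$, then the number of incidences between these lines and any $k$ points is
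\begin{equation}\label{eqn:GK}
O\big(k^{1/2}l^{3/4}+k^{2/3}l^{1/3}b^{1/3}+k+l\big).
\end{equation}
By a generic projection, the same bound holds in all higher dimensions.

\begin{defn}
A scale $M$ is \emph{structured} over $K$ if $\gg(r/M)^2$ tubes of scale $M$ contain a set $S$ with the following properties: $|S|\gg MN^2$, and $S-S$ lies in a box over $K$ of size $O(MN^2)$ whose interval is contained in the convex hull of the window.
\end{defn}

\begin{lem}\label{lem:local}
Some scale $M_1=O(1)$ is structured over a field $K$ from a finite list depending only on $\delta$.
\end{lem}

\begin{proof}
Let $t$ be a power of two, to be chosen large in terms of $\delta$, and set $M_1=tM_0$. In this proof, dependence on $t$ is shown by a subscript. Apply Lemma~\ref{lem:merge} to the sets from Lemma~\ref{lem:bsg} and fix one of the resulting tubes $T$, with its family $\cS$. Each $S\in\cS$ has $|S|\asymp N^2$, $S\sim S$ and $|\pi_{a_S}(S)|\ll N$ for a slope $a_S$ in its window. It suffices to find the required set in $T$, since we may then pass to the most popular field.

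\medskip\noindent
\emph{Passing to commensurable sets.} Join two members of $\cS$ if they share at least $t^{-5}N^2$ points. The members of a connected component are commensurable, with constants depending on $t$. Only $O(N^2/t)$ points lie in two members that are not joined. Delete these points from every member. Each member still has size $\asymp N^2$, and different components now have disjoint unions. Since $|T|\ll tN^2$ and $|\cS|\gg t^2$, some component has $k$ members and a union $U$ with
\begin{equation}\label{eqn:component}
|U|\ll kN^2/t,\qquad|U|\ll tN^2,\qquad|U+U+U|\ll_tN^2.
\end{equation}
Members with the same slope are disjoint, so each slope occurs $O(k/t)$ times in this component. We may therefore choose three slopes $b_1<b_2<b_3$ that occur, and define $\xi,\zeta$ by (\ref{eqn:coords}). Let $\cS'$ consist of the members of the component with $a_S\ne b_3$, so that $|\cS'|\ge k/2$. For $S\in\cS'$, the map $\pi_{a_S}$ is a multiple of $\xi+\lambda_S\zeta$ for some $\lambda_S\in\RR$.

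\medskip\noindent
\emph{Finding the field.} For each slope $a$ that occurs, $\pi_a$ has a fibre with $\gg N$ points of $U$. Hence $|\pi_a(U+U)|\ll|U+U+U|/N\ll_tN$. Let $X=\xi(U)$ and $Y=\zeta(U)$. As $|X||Y|\ge|U|\gg N^2$, both sets have size $\asymp_tN$ and bounded doubling. If $\lambda_S\ne0$, the large fibre also shows that $X$ meets a translate of $-\lambda_S\cdot Y$ in $\gg N$ elements, so $X\sim_t\lambda_S\cdot Y$. The slope $b_2$ gives $X\sim_tY$. Therefore, $A=X\cup Y$ satisfies $A\sim_t\lambda_S\cdot A$ whenever $\lambda_S\ne0$.

By Lemma~\ref{lem:finite}, the $\lambda_S$ lie in a finite set depending only on $\delta$ and $t$. So the field $K$ that they generate belongs to a finite list. Choose monomials $\mu_1,\dots,\mu_d$ of bounded degree in the $\lambda_S$ which span $K$ over $\QQ$. Then $A\sim_t\mu_i\cdot A$ for each $i$, so $|A+\mu_1\cdot A+\dots+\mu_d\cdot A|\ll_t|A|$.

Let $f$ be a $K$-linear map from the $K$-span of $A$ to $K$ which is injective on $A$. Applying Theorem~\ref{thm:freiman} to $f(A)$, write
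\[f(a)=v_0+\sum_j\alpha_j(a)v_j,\qquad\alpha_j(a)\in\cO_K(X_j),\qquad X_j\ll_tN.\]
Let $\psi(a)\in K^h\subseteq\RR^h$ be the vector listing the coordinates of $a$ in a fixed basis of the $K$-span of $A$, followed by the numbers $\alpha_j(a)$. Suppose that $x,x',y,y'\in A$ satisfy $x+\lambda_Sy=x'+\lambda_Sy'$. Applying $f$ and clearing the denominator of $\lambda_S$ gives a relation between the $v_j$ with coefficients in $\cO_K(O_t(X_j))$. If $p=O_t(1)$ is chosen large enough in Theorem~\ref{thm:freiman}, this relation is trivial. Thus,
\begin{equation}\label{eqn:lift}
\psi(x)+\lambda_S\psi(y)=\psi(x')+\lambda_S\psi(y').
\end{equation}

\medskip\noindent
\emph{Reducing to one side.} To each $z\in U$, associate the line
\[\ell_z=\{(\lambda,\psi(\xi(z))+\lambda\psi(\zeta(z))):\lambda\in\RR\}\subset\RR^{1+h}.\]
These lines are distinct. By (\ref{eqn:lift}), for each $S\in\cS'$, the lines $\ell_z$ with $z\in S$ meet the hyperplane $\lambda=\lambda_S$ in $O(N)$ points. We obtain $O(kN)$ points with $\gg kN^2$ incidences. Let $b$ be the largest number of the $\ell_z$ in one plane. By (\ref{eqn:component}), $|U|^{3/4}\ll(kN^2/t)^{1/2}(tN^2)^{1/4}$, so (\ref{eqn:GK}) gives
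\[kN^2\ll kN^2t^{-1/4}+kN^{4/3}(b/t)^{1/3}+kN+kN^2/t.\]
The implied constant does not depend on $t$. We now fix $t$ large enough to conclude that $b\gg tN^2$.

Let $U'\subseteq U$ index $b$ coplanar lines. The directions in their plane with first coordinate zero form a one-dimensional space $\{0\}\times\RR w$. So, for $z,z'\in U'$, the vectors $\psi(\xi(z))-\psi(\xi(z'))$ and $\psi(\zeta(z))-\psi(\zeta(z'))$ lie in $\RR w\cap K^h$. Some of them are non-zero, so we may take $w$ to be one of them, and then all lie in $Kw$. As $f$ is injective on $A$, the vector $w$ has a non-zero entry in the position of some $\alpha_j$. It follows that there is $\theta\ne0$ such that
\[a-a'=\theta(\alpha_j(a)-\alpha_j(a'))\qquad\text{whenever }\psi(a)-\psi(a')\in Kw.\]
Let $u,v$ be the vectors with $(\xi,\zeta)$-coordinates $(\theta,0)$ and $(0,\theta)$. Then
\[U'-U'\subseteq\cO_K(N')u+\cO_K(N')v\]
for some $N\le N'\ll_tN$. The set on the right is $\Gamma\cap(E\times\Omega)$, where $\Gamma=\cO_Ku+\cO_Kv$, $\Omega$ is balanced and $E=\{|\xi|,|\zeta|\le|\theta|N'^{1/d}\}$. Enlarging $E$ as in Lemma~\ref{lem:real}(4) gives a box of size $O_t(N^2)$ whose interval lies in $[b_1,b_3]$, as required.
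\end{proof}

\section{Proof of the parallel case}\label{sec:global}

We now come to the induction on scales. The point of the next lemma is that the constants do not depend on $t$.

\begin{lem}\label{lem:step}
If $M$ is structured over $K$ and $t\le\min(N^{1/(2d)},r/M)$ is a power of two, then $tM$ is structured over $K$, with implied constants independent of $t$.
\end{lem}

\begin{proof}
Write $\nu=MN^2$ and fix a tube $T$ and family $\cS$ given by Lemma~\ref{lem:merge}. For $S\in\cS$, let $B_S\supseteq S-S$ be the box of its piece, which has size $\asymp\nu$, and let $J_S$ be the interval of this box. If $t$ is bounded, then any $S\in\cS$ has the required properties. We may thus assume that $t$ is large.

Since $\sum_S|S|\gg t^2\nu$ and $|T|\le t\nu$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:CS}
\sum_{S\ne S'}|S\cap S'|\gg t^3\nu.
\end{equation}
Let $\eta>0$ be a small constant. The pairs with $|S\cap S'|\le\eta\nu/t$ contribute $O(\eta t^3\nu)$ to this sum. The members containing a given point have different windows and hence disjoint intervals. By Lemma~\ref{lem:real}(3), only $O(\eta t^2)$ pairs of them have $D(J_S,J_{S'})\le\eta t$. Summing over the points of $T$, such pairs also contribute $O(\eta t^3\nu)$. Fix $\eta$ so that the remaining pairs, which we call \emph{good}, contribute $\gg t^3\nu$ to (\ref{eqn:CS}). We may assume that $\eta t\ge1$.

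For a good pair, $B_S\cap B_{S'}$ contains a translate of $S\cap S'$. Since $t\le N^{1/(2d)}$, Lemma~\ref{lem:overlap} applies and gives
\[\frac{\nu}{t}\ll|S\cap S'|\le|B_S\cap B_{S'}|\ll\frac{\nu}{D(J_S,J_{S'})}\ll\frac{\nu}{t}.\]
All of these quantities therefore have the same order. In particular, $D(J_S,J_{S'})\asymp t$, the second part of Lemma~\ref{lem:overlap} applies and there are $\gg t^4$ good pairs.

Hence, some $S_0\in\cS$ forms a good pair with $\gg t^2$ members $S$ for which $|J_S|\ge|J_{S_0}|$. Let $U$ be the union of these members. Each point lies in at most $t$ of them, so $|U|\gg t\nu$. Write $B_{S_0}=\Gamma\cap(E(J,s)\times\Omega)$. By Lemma~\ref{lem:overlap}, there is a single integer $q=O(1)$ such that each of these members satisfies
\[B_S\subseteq q^{-1}\Gamma\cap(E(J_S,qs)\times q\Omega).\]
The convex hull of the window of $T$ has length at least $D(J,J_S)(|J||J_S|)^{1/2}\ge\eta t|J|$. It therefore contains an interval $J^*\supseteq J$ of length $\eta t|J|$. By Lemma~\ref{lem:real}(2), there is $s^*\ll st^{1/2}$ such that $E(J^*,s^*)$ contains $E(J,s)$ and all of the $E(J_S,qs)$.

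Every member in the union meets $S_0$, so each element of $U-U$ lies in some $B_S+B_{S_0}+B_{S'}$. Thus,
\[U-U\subseteq q^{-1}\Gamma\cap(E(J^*,3s^*)\times3q\Omega).\]
The set on the right contains $B_{S_0}$, so it is a box. By (\ref{eqn:boxsize}), its size is $O(t\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
Start from Lemma~\ref{lem:local} and apply Lemma~\ref{lem:step} repeatedly, each time with the largest permitted $t$. Since $r\le N^{1/\eps}$, after $O(d/\eps)$ steps we find that the scale $r$ is structured. So there is $S\subseteq P$ with $|S|\gg rN^2$ such that $S-S$ lies in a box $B$ of size $O(rN^2)$.

The body defining $B$ is balanced, so Lemma~\ref{lem:john} gives $B\subseteq\cO_K(X)u+\cO_K(Y)v$ with $XY\ll rN^2$. Here $u,v$ is a basis of a $K$-plane and hence of $\RR^2$. As $B$ contains a grid with sides $N$, each of the two coordinates takes $\gg N$ values on $B$. Thus, $X,Y\gg N$. After multiplying $X$ and $Y$ by a constant and translating, we obtain the required grid containing $S$.
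\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dilates}]
Assume that $\delta\le1/2$ and choose $\lceil\delta H^2\rceil$ of the given $\lambda$. Let $P=A\times A$ and let $L$ consist of the lines with these slopes that meet $P$. Theorem~\ref{thm:parallel} applies with $r=H^2$, $N=|A|/H$ and $\eps/2$ in place of $\eps$. It gives $S\subseteq P$ with $|S|\gg|A|^2$ and $S-S\subseteq G=\cO_K(X)u+\cO_K(Y)v$, where $XY\ll|A|^2$.

Let $G_1,G_2$ be the intersections of $G$ with the coordinate axes. The set $S$ has a row and a column of size $\gg|A|$, so $|G_1|,|G_2|\gg|A|$. Since $|G_1||G_2|\le|G+G|\ll|A|^2$, we have $|G_1|\ll|A|$. The first axis meets $Ku+Kv$ in a one-dimensional $K$-space. By Lemma~\ref{lem:john}, $G_1\subseteq\theta\cdot\cO_K(O(|A|))\times\{0\}$ for some $\theta$. The large row of $S$ lies in a translate of this set.
\end{proof}

\section{General pencils}\label{sec:pencils}

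To deduce Theorem~\ref{thm:main}, we must show that many of the centres are collinear. We use two known estimates. Chang and Solymosi~\cite{CS07} showed that there is an absolute $\kappa>0$ with the following property: if four pencils of at most $k$ lines have distinct centres, not all on one line, then $O(k^{2-\kappa})$ points lie on a line from each. Elekes, Nathanson and Ruzsa~\cite{ENR00} showed that $|A+A||A^{-1}+A^{-1}|\gg|A|^{5/2}$ for every finite $A\subset\RR\setminus\{0\}$.

The complement of a line $\ell$ in the projective plane is an affine plane. We call a grid in this plane an \emph{$\ell$-grid}.

\begin{lem}\label{lem:charts}
Let $G_0$ be an $\ell_0$-grid and $G_1$ an $\ell_1$-grid, both with sides at least $N$ and size $O(\nu)$. If $\ell_0\ne\ell_1$, then $|G_0\cap G_1|\ll\nu N^{-1/5}$.
\end{lem}

\begin{proof}
We may choose affine coordinates $(x,y)$ off $\ell_0$ so that $(1/x,y/x)$ are affine coordinates off $\ell_1$. Let $U=G_0\cap G_1$, let $A$ be its set of $x$-coordinates and let $k$ be the largest number of points of $U$ on one vertical line. Then $|A|\ge|U|/k$. Adding in the first chart, $k|A+A|\le|U+U+U|\ll\nu$. Similarly, $k|A^{-1}+A^{-1}|\ll\nu$. Hence $(|U|/k)^{5/2}\ll(\nu/k)^2$, that is, $|U|\ll\nu^{4/5}k^{1/5}$. One of the basis vectors of $G_0$, say $u$, is not vertical, so $kN\ll|U+\cO_K(N)u|\ll\nu$. The result follows.
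\end{proof}

\begin{lem}\label{lem:collinear}
Under the hypotheses of Theorem~\ref{thm:main}, there is a line $\ell$ such that the pencils with centres on $\ell$ have $\gg r^2N^2$ incidences with points of $P$ that are not centres.
\end{lem}

\begin{proof}
The hypotheses imply that $r$ is large and $r\le N^{3/\eps}$. Let $Z$ be the set of centres and assign each line of $L$ to one pencil. Remove $Z$ from $P$, which, by (\ref{eqn:ST}), loses $O(r^2N)$ incidences. Each point now lies on at most one line of each pencil. Let $c=\min(\kappa/8,1/25)$, $h=\lceil3/(c\eps)\rceil$, $t=r^{1/h}$ and $M_j=t^j$. Then $t$ is large and $t\le N^c$.

\medskip\noindent
\emph{Cells.} Dualise, so that $L$ becomes a set of points in $\RR^2$ and $P\cup Z$ becomes a set of lines. Give the members of $P$ weight $1$ and those of $Z$ weight $N^2$, for a total of $O(rN^2)$. The cutting lemma~\cite{CF90,M91} says that any triangle can be cut into $O(t^2)$ triangles, each crossed by at most a $1/t$ fraction of the weight crossing the original. Start with a triangle at level $h$ whose interior contains the duals of $L$, and cut repeatedly down to level $1$. At level $j$, there are $O((r/M_j)^2)$ triangles, each crossed by weight $O(M_jN^2)$.

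Discard the $O(r^2)$ lines of $L$ dual to vertices. By (\ref{eqn:ST}), this loses $O(r^2N^{4/3}+rN^2)$ incidences. For a triangle $\Delta$, let $L_\Delta$ be the set of remaining lines whose duals lie in $\Delta$, breaking ties by a common small generic shift. Let $P_\Delta$ and $Z_\Delta$ be the points of $P$ and $Z$ on these lines. The dual of any such point crosses $\Delta$ or contains one of its sides. So, at level $j$,
\[|P_\Delta|\ll M_jN^2,\qquad|Z_\Delta|\ll M_j,\qquad I(P,L_\Delta)\le|P_\Delta||Z_\Delta|\ll M_j^2N^2.\]
At most $(r/M_j)^2/Q$ triangles of level $j$ have $|L_\Delta|>QM_j^2N$. Discarding their lines, at all levels, loses $O(r^2N^2/Q)$ incidences. Taking $Q$ to be a large constant, we may assume that $|L_\Delta|\ll M_j^2N$ always holds and that $\gg r^2N^2$ incidences remain.

Call a triangle $\Delta$ of level $j$ \emph{aligned} if there is a line $\ell_\Delta$ such that the members of $L_\Delta$ with centres on $\ell_\Delta$ have $\gg M_j^2N^2$ incidences. We show by induction that $\gg(r/M_j)^2$ triangles of level $j$ are aligned. The case $j=h$ is the lemma.

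\medskip\noindent
\emph{The first level.} There are $\gg(r/t)^2$ triangles with $I(P,L_\Delta)\gg t^2N^2$. Fix one of them. For $p\in P_\Delta$, let $Z(p)$ be the set of centres of the lines of $L_\Delta$ through $p$. By the Chang--Solymosi theorem, $Z(p)$ contains four non-collinear points for only $O(t^4(t^2N)^{2-\kappa})$ points $p$. These have $O(t^9N^{2-\kappa})$ incidences, which is negligible because $t\le N^{\kappa/8}$. Hence, $\gg t^2N^2$ incidences come from points for which $|Z(p)|\gg t$ and $Z(p)$ is collinear. By (\ref{eqn:ST}), only $O(1)$ lines contain $\gg t$ points of $Z_\Delta$. One of them shows that $\Delta$ is aligned.

\medskip\noindent
\emph{The inductive step.} Write $M=M_j$ and $\nu=MN^2$. Let $\Delta$ be aligned at level $j$ and send $\ell_\Delta$ to infinity. This loses only the $O(\nu)$ incidences on $\ell_\Delta$ itself. Apply Theorem~\ref{thm:parallel}, with a constant multiple of $M$ in place of $r$. We obtain a set $S_\Delta\subseteq P_\Delta$ of size $\asymp\nu$ inside an $\ell_\Delta$-grid with sides at least $N$ and size $O(\nu)$. Each point of $S_\Delta$ lies on $\gg M$ lines of $L_\Delta$.

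Since each triangle has $O(t^2)$ children, $\gg(r/tM)^2$ triangles of level $j+1$ have $\gg t^2$ aligned children. Fix one of them and group its aligned children $\Delta$ according to the line $\ell_\Delta$. By Lemma~\ref{lem:charts}, only $O(t^4\nu N^{-1/5})=O(\nu N^{-1/25})$ points lie in sets $S_\Delta$ from different groups. Delete these points. The groups then have disjoint unions, all inside a set of size $O(t\nu)$. So some group has $k$ members and a union of size $O(k\nu/t)$.

This union has $\gg kM^2N^2$ incidences with the $O(kM^2N)$ lines belonging to the triangles in the group. By (\ref{eqn:ST}),
\[kM^2N^2\ll(k^2M^3N^3/t)^{2/3}+kMN^2/t+kM^2N.\]
The last two terms are negligible, so $k\gg t^2$. The lines of the parent with centres on the common line of the group therefore have $\gg t^2M^2N^2$ incidences. That is, the parent is aligned.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
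Send the line from Lemma~\ref{lem:collinear} to infinity, losing at most $n$ incidences, and apply Theorem~\ref{thm:parallel} to the pencils centred on it. After an affine transformation, we obtain $G=\cO_K(X_0)\times\cO_K(Y_0)$ with $X_0,Y_0\ge N$, $X_0Y_0\ll rN^2$ and $I(P\cap G,L)\gg r^2N^2$. As $|L|=r^2N$, at least half of these incidences are on lines containing $\gg N$ points of $G$.

The points of $G$ on such a line lie in a $d$-dimensional affine subspace of $K_\RR^2$. They also lie in the unit ball of the norm $\max(\|\alpha\|X_0^{-1/d},\|\beta\|Y_0^{-1/d})$. By a volume argument, two of them are at distance $O(N^{-1/d})$. Their difference is a non-zero vector in $\cO_K(X)\times\cO_K(Y)$, where $X=C'X_0/N$ and $Y=C'Y_0/N$ for a constant $C'\ge1$. Thus, all of these lines and all points of $G$ belong to $\cG_K(X,Y,N)$. Since $XY\ll r$, this completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

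\noindent
{\bf Arbitrary configurations.}
The main problem left open is to classify extremal configurations with no hypothesis on pencils. Further examples must then be allowed. For instance, take as points and as lines the primitive integer vectors in $[-H,H]^3$, read as homogeneous coordinates. There are $\asymp H^3$ of each and $\asymp H^4$ incidences, but $O(H)$ pencils contain only $O(H^{8/3})$ of the lines. A natural guess is that every extremal point set is essentially the projectivisation of some $\cO_K(X)\times\cO_K(Y)\times\cO_K(Z)$, with Theorem~\ref{thm:main} covering the case $Z=O(1)$. The first obstacle is to find a substitute for Lemma~\ref{lem:bsg}, where the pencils supply the additive structure.

\vspace{3mm}
\noindent
{\bf Short lines.}
Lemma~\ref{lem:local} needs only that $r$ and $N$ exceed a constant. The hypothesis $m\le n^{2-\eps}$ is used solely to bound the number of steps in the two inductions, each of which worsens the constants. It would be interesting to know whether Theorem~\ref{thm:main} holds in the full range $Cn^{1/2}\le m\le n^2/C$.

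\begin{thebibliography}{99}

\bibitem{B99}
J. Bourgain, On the dimension of Kakeya sets and related maximal inequalities, {\it Geom. Funct. Anal.} {\bf 9} (1999), 256--282.

\bibitem{B08}
B. Bukh, Sums of dilates, {\it Combin. Probab. Comput.} {\bf 17} (2008), 627--639.

\bibitem{CS07}
M.-C. Chang and J. Solymosi, Sum-product theorems and incidence geometry, {\it J. Eur. Math. Soc.} {\bf 9} (2007), 545--560.

\bibitem{CF90}
B. Chazelle and J. Friedman, A deterministic view of random sampling and its use in geometry, {\it Combinatorica} {\bf 10} (1990), 229--249.

\bibitem{CL25}
D. Conlon and J. Lim, Sums of algebraic dilates, arXiv preprint, August 2025.

\bibitem{C23}
G. Currier, Sharp Szemer\'edi--Trotter constructions from arbitrary number fields, arXiv preprint, 2023.

\bibitem{CSY24}
G. Currier, J. Solymosi and H.-H. H. Yu, On the structure of extremal point-line arrangements, arXiv preprint, 2024.

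\bibitem{E02}
G. Elekes, SUMS versus PRODUCTS in number theory, algebra and Erd\H{o}s geometry, in Paul Erd\H{o}s and his Mathematics II, 241--290, Bolyai Soc. Math. Stud., 11, Budapest, 2002.

\bibitem{ENR00}
G. Elekes, M. B. Nathanson and I. Z. Ruzsa, Convexity and sumsets, {\it J. Number Theory} {\bf 83} (2000), 194--201.

\bibitem{GK15}
L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, {\it Ann. of Math.} {\bf 181} (2015), 155--190.

\bibitem{GS21}
L. Guth and O. Silier, Sharp Szemer\'edi--Trotter constructions in the plane, arXiv preprint, 2021.

\bibitem{KS23}
N. H. Katz and O. Silier, Structure of cell decompositions in extremal Szemer\'edi--Trotter examples, arXiv preprint, 2023.

\bibitem{KL06}
S. Konyagin and I. \L aba, Distance sets of well-distributed planar sets for polygonal norms, {\it Israel J. Math.} {\bf 152} (2006), 157--179.

\bibitem{KP24}
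D. Krachun and F. Petrov, Tight lower bound on $|A+\lambda A|$ for algebraic integer $\lambda$, preprint available at arXiv:2311.09399 [math.CO].

\bibitem{M91}
J. Matou\v{s}ek, Cutting hyperplane arrangements, {\it Discrete Comput. Geom.} {\bf 6} (1991), 385--406.

\bibitem{R94}
I. Z. Ruzsa, Generalized arithmetical progressions and sumsets, {\it Acta Math. Hungar.} {\bf 65} (1994), 379--388.

\bibitem{S08}
T. Sanders, Appendix to ``Roth's theorem on progressions revisited'' by J. Bourgain, {\it J. Anal. Math.} {\bf 104} (2008), 193--206.

\bibitem{ShS15}
M. Sharir and N. Solomon, Incidences between points and lines in three dimensions, in Proceedings of the 31st International Symposium on Computational Geometry, 553--568, 2015.

\bibitem{SS24}
A. Sheffer and O. Silier, A structural Szemer\'edi--Trotter theorem for Cartesian products, {\it Discrete Comput. Geom.} {\bf 71} (2024), 646--666.

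\bibitem{ST83}
E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry, {\it Combinatorica} {\bf 3} (1983), 381--392.

\bibitem{TV06}
T. Tao and V. Vu, {\bf Additive combinatorics}, Cambridge University Press, Cambridge, 2006.

\bibitem{U82}
P. Ungar, $2N$ noncollinear points determine at least $2N$ directions, {\it J. Combin. Theory Ser. A} {\bf 33} (1982), 343--347.

\end{thebibliography}
\end{document}
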